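# Optimal Vertex-Connectivity Augmentation in Directed Graphs with O(n²) Maximum Flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that, for an $n$-vertex directed graph $G$ and any integer $1\le k<n$, finds a smallest set of new edges that makes $G$ $k$-vertex-connected. It uses $O(n^2)$ Maximum Flow computations on $O(n)$-vertex networks, and runs in time $O(n^{4+o(1)})$. To our knowledge, the best earlier bound is the $O(n^7)$ of Végh and Benczúr (SODA 2005). The algorithm also outputs a certificate of optimality.

In terms of techniques, we turn the primal-dual method of Végh and Benczúr into a search that generates one vertex-cut at a time. The generated cuts never cross, and a degree argument bounds their number by $O(n)$, even when the solution has $\Theta(n^2)$ edges.

## 1 Introduction

Computing the connectivity of a directed graph has recently become much faster. Mosenzon [Mos25] and Quanrud [Qua25] obtained almost-linear time $(1+\epsilon)$-approximations for Global Minimum Edge-Cut and Global Minimum Vertex-Cut. Exact almost-linear time algorithms followed for the edge version [FLSW26] and for arborescence packing [FSWZ26].

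These algorithms find a small cut, or certify that there is none. We study how to eliminate all small cuts. In the (directed) *Vertex-Connectivity Augmentation* problem, the input is a simple $n$-vertex directed graph $G$ and an integer $1\le k<n$. The goal is to add as few edges as possible so that every vertex-cut $(L,S,R)$ of the resulting graph has $|S|\ge k$. Any missing edge may be added.

Eswaran and Tarjan [ET76] solved the case $k=1$. For general $k$, Frank and Jordán [FJ95] proved a min-max theorem, and derived a polynomial-time algorithm from it using the ellipsoid method. Combinatorial algorithms were later given for fixed $k$ [FJ99], and for inputs that are already $(k-1)$-connected [FV08]. Végh and Benczúr [VB08] gave a combinatorial algorithm for the general problem, with running time $O(n^7)$. By comparison, undirected *edge*-connectivity augmentation can be solved in near-linear time [CLP22].

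| Reference | Setting | Running time |
|---|---|---|
| [ET76] | $k=1$ | linear |
| [FJ95] | any $k$ | polynomial, via the ellipsoid method |
| [VB08] | any $k$ | $O(n^7)$ |
| This paper | any $k$ | $O(n^{4+o(1)})$ |

*Table 1: Exact algorithms for directed Vertex-Connectivity Augmentation.*

### 1.1 Our Results

Call two vertex-cuts $(L,S,R)$ and $(L',S',R')$ *independent* if $L\times R$ and $L'\times R'$ are disjoint. Every solution must add at least $k-|S|$ edges from $L$ to $R$ (Lemma 2.1). Summing $k-|S|$ over pairwise independent vertex-cuts therefore gives a lower bound on the optimum.

**Theorem 1.1.** *There is a deterministic algorithm that, given a simple directed $n$-vertex graph $G$ and an integer $1\le k<n$, outputs a set $F$ of new edges such that $G+F$ is $k$-vertex-connected, and a family $\mathcal D$ of pairwise independent vertex-cuts of $G$ with*
$$|F|=\sum_{(L,S,R)\in\mathcal D}(k-|S|).$$
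*In particular, $F$ is optimal. The algorithm performs $O(n^2)$ Maximum Flow computations on $O(n)$-vertex networks with polynomially bounded capacities, and $O(n^4)$ further work. Its running time is $O(n^{4+o(1)})$.*

With Dinitz's algorithm as the flow subroutine, the algorithm is combinatorial and runs in time $O(n^{4.5})$. The proof does not use the Frank–Jordán theorem.

The theorem falls short of the almost-linear bounds known for finding a single cut. It also does not address the undirected version of the problem, whose polynomial-time solvability remains open (see [KT26]).

### 1.2 Technical Overview

We maintain a feasible solution $F$. Call a vertex-cut of $G$ *tight* if $F$ has exactly as many edges across it as it needs. To certify optimality, it suffices to find pairwise independent tight cuts such that every edge of $F$ crosses one of them.

The method of [VB08] assigns to each edge of $F$ the largest tight cut that it crosses, in a natural order on cuts. Conflicting cuts are pushed down in this order. If some edge runs out of cuts, endpoints are shifted along a chain of edges until one edge becomes redundant. We take both the pushing and the shifting from that work. The obstacle to a fast implementation is that $F$ can have $\Theta(n^2)$ edges, each of whose cuts can be pushed many times.

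We instead build a single sequence of cuts, called a *trace*. Each new cut is the largest one available to its edge, given all the earlier cuts. This has three consequences.

1. No two cuts of the trace cross. (Cross-free families also underlie the algorithm of [FV08].)
2. The trace is short. A cross-free family can have quadratic size in general. In a $k$-connected graph, however, each vertex misses at most $n-k-1$ out-neighbors. This forces the small sides of the cuts to be laminar, unless they are single vertices. We handle single-vertex sides separately, with at most one flow computation per vertex.
3. The chain of shifts is short. Each shift preserves a prefix of the trace and discards the rest.

Thus $O(n)$ flow computations either certify $F$ or remove an edge from it. Finally, we start within $4n$ edges of the optimum by first satisfying the degree constraints optimally. This initialization follows Cheriyan and Thurimella [CT00], who analyze it with a theorem of Mader [Mad85]. Here it follows from the counting lemma that bounds the trace.

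### 1.3 Organization

Section 2 contains preliminaries and the counting lemma. Section 3 proves Theorem 1.1. Appendix A contains two standard proofs omitted from Section 2.

## 2 Preliminaries

Fix the input graph $G=(V,E)$, and let $\Delta=n-k\ge1$.

**Links and Cuts.** A *link* is an ordered pair $(u,v)\notin E$ with $u\ne v$. Its *tail* is $u$ and its *head* is $v$. A *cut* is a pair $X=(L_X,R_X)$ of disjoint non-empty vertex sets such that no edge of $G$ goes from $L_X$ to $R_X$. We identify it with the vertex-cut $(L_X,S_X,R_X)$, where $S_X=V\setminus(L_X\cup R_X)$. A link *covers* $X$ if it belongs to $L_X\times R_X$. A cut is *proper* if $|L_X|,|R_X|\ge2$.

**Slack.** For a set $F$ of links, let $c_F(X)$ be the number of links of $F$ that cover $X$. The *slack* of $X$ is
$$\sigma_F(X)=c_F(X)+|S_X|-k=c_F(X)+\Delta-|L_X|-|R_X|.$$
We call $F$ *feasible* if $G+F$ is $k$-vertex-connected, and let $\mathsf{OPT}$ denote the minimum size of a feasible set.

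**Lemma 2.1.** *$F$ is feasible if and only if $\sigma_F(X)\ge0$ for every cut $X$.*

For a feasible $F$, a cut is *tight* (or *$F$-tight*) if its slack is zero. A link can be deleted from $F$ without losing feasibility exactly when it covers no tight cut.

**Missing Neighbors.** Let $M^+(u)=\{v\ne u:(u,v)\notin E\cup F\}$ and $M^-(v)=\{u\ne v:(u,v)\notin E\cup F\}$. Cuts that are not proper have slack
$$\sigma_F(\{u\},R)=\Delta-1-|R\cap M^+(u)|,\qquad \sigma_F(L,\{v\})=\Delta-1-|L\cap M^-(v)|.\tag{1}$$
Hence, if $F$ is feasible, then $|M^+(u)|,|M^-(u)|\le\Delta-1$ for every vertex $u$.

### 2.1 Submodularity of Cuts

Write $X\preceq Y$ if $L_X\subseteq L_Y$ and $R_X\supseteq R_Y$. The words *largest* and *smallest*, applied to cuts, refer to this order.

Two cuts are *dependent* if they are not independent, that is, if both $L_X\cap L_Y$ and $R_X\cap R_Y$ are non-empty. They *cross* if they are dependent and incomparable. A family is *cross-free* if no two of its members cross. Dependent cuts $X,Y$ define two further cuts:
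$$X\wedge Y=(L_X\cap L_Y,\;R_X\cup R_Y),\qquad X\vee Y=(L_X\cup L_Y,\;R_X\cap R_Y).$$

A link $(u,v)$ is *diagonal* for $X,Y$ if it covers $X$ while $u\notin L_Y$ and $v\notin R_Y$, or if the same holds with $X$ and $Y$ exchanged. A non-diagonal link that covers $X$ or $Y$ also covers $X\wedge Y$ or $X\vee Y$.

**Lemma 2.2.** *If $X,Y$ are dependent, and exactly $\delta$ links of $F$ are diagonal for them, then*
$$\sigma_F(X)+\sigma_F(Y)=\sigma_F(X\wedge Y)+\sigma_F(X\vee Y)+\delta.$$
*In particular, if $F$ is feasible and $X,Y$ are tight, then $X\wedge Y$ and $X\vee Y$ are tight, and $\delta=0$.*

Cuts covered by a common link are dependent. So, if a link covers any tight cut, there is a smallest tight cut that it covers.

### 2.2 Fast Algorithms for Maximum Flow

**Lemma 2.3 ([vdBCK+23]).** *An integral maximum flow in an $m$-edge network with polynomially bounded integral capacities can be computed deterministically in time $O(m^{1+o(1)})$.*

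We also use the standard description of all minimum cuts [PQ80]. Given a maximum $a$-$b$ flow, a node set $Q$ with $b\in Q$ and $a\notin Q$ is the sink side of a minimum cut if and only if no residual edge enters $Q$.

### 2.3 Counting Tight Cuts

**Lemma 2.4.** *Let $F$ be feasible, and let $\mathcal C$ be a cross-free family of distinct proper tight cuts. Then $|\mathcal C|\le5n$, and at most $4n$ links of $F$ cover a member of $\mathcal C$.*

**Proof.** Consider $X\in\mathcal C$ and $u\in L_X$, and let $a$ be the number of links of $F$ from $u$ to $R_X$. Removing $u$ from $L_X$ gives a cut of slack $1-a$, so $a\le1$. Tightness gives $|L_X|+|R_X|\ge\Delta+a$. Since $|R_X\cap M^+(u)|=|R_X|-a$, we get
$$|R_X\cap M^+(u)|\ge\begin{cases}\Delta/2&\text{if }|L_X|<|R_X|,\\(\Delta-1)/2&\text{if }|L_X|=|R_X|.\end{cases}\tag{2}$$
We split $\mathcal C$ into three classes.

*Cuts with $|L_X|<|R_X|$.* By (2) and $|M^+(u)|\le\Delta-1$, any two such cuts with $u$ on their left side are dependent. They therefore form a chain $\mathcal C_u$. A link with tail $u$ that covers a member of $\mathcal C_u$ also covers its smallest member, so $F$ has at most one such link. Thus at most $n$ links cover a cut of this class.

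The left sides form a laminar family of sets of size at least two, so at most $n$ distinct left sides occur. Cuts with the same left side form a chain. Let $X$ be a member of such a chain other than the largest, and let $X'$ be the next larger member. Both are tight and $R_{X'}\subsetneq R_X$, so some link $(u,v)\in F$ covers $X$ but not $X'$. Then $X$ is the largest member of $\mathcal C_u$ covered by $(u,v)$, so different cuts $X$ give different links. Hence this class has at most $2n$ cuts.

*Cuts with $|L_X|>|R_X|$.* Reversing all edges and links gives the same bounds.

*Cuts with $|L_X|=|R_X|$.* Two distinct such cuts are incomparable, and hence independent. If this class is non-empty, then $\Delta-1\ge|R_X|-a\ge1$. By (2), each vertex is then on the left side of at most two of these cuts. So there are at most $n$ such cuts, covered by at most $2n$ links. ∎

## 3 Algorithm for Vertex-Connectivity Augmentation: Proof of Theorem 1.1

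We first describe the algorithm in terms of three claims, which are proved in the subsections below.

**The Initial Solution.** The algorithm starts from the following set of links.

**Claim 3.1.** *A feasible set $F$ with $|F|\le\mathsf{OPT}+4n$ can be found with $O(n^2)$ flow computations and $O(n^4)$ further work.*

**Blocking and Traces.** Let $F$ be feasible. An *entry* is a pair $(g,W)$, where $g=(u,v)\in F$ covers the tight cut $W$. The entry *blocks* a cut $X$ if
$$u\in L_X,\qquad v\notin R_X,\qquad R_X\cap R_W\ne\emptyset.$$
In words, $g$ does not cover $X$, but it would if its head were moved to a suitable vertex of $R_W$.

**Definition 3.2 (Trace).** For a sequence of entries $(f_1,W_1),\dots,(f_q,W_q)$, let $\mathcal U_r$ be the family of tight cuts blocked by none of the first $r$ entries. The sequence is a *trace* for $F$ if each $W_r$ is the largest cut of $\mathcal U_{r-1}$ covered by $f_r$. A link of $F$ is *stuck* if it covers no cut of $\mathcal U_q$.

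The same link may appear in several entries. The empty sequence is a trace.

**Main Loop of the Algorithm.** The algorithm works in phases, using two procedures.

**Claim 3.3.** *Given a feasible $F$, the procedure* Search *returns either a family $\mathcal D$ as in Theorem 1.1, or a trace of length at most $6n$ together with a stuck link. It uses $O(n)$ flow computations and $O(n^3)$ further work.*

**Claim 3.4.** *Given a feasible $F$, a trace of length at most $6n$, and a stuck link, the procedure* Exchange *returns one of the following:*

- *a feasible set of size $|F|-1$; or*
- *a feasible set of size $|F|$, a strictly shorter trace for it, and a link that is stuck for this trace.*

*It uses one flow computation and $O(n^2)$ further work.*

Each phase begins by calling Search. If a family $\mathcal D$ is returned, the algorithm outputs $F$ and $\mathcal D$. Otherwise, it applies Exchange repeatedly until $|F|$ decreases, which ends the phase.

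**Running Time Analysis.** A phase calls Exchange at most $6n+1$ times, so it uses $O(n)$ flow computations and $O(n^3)$ further work. By Claim 3.1, there are at most $4n+1$ phases. Every network we construct has $O(n)$ nodes and $O(n^2)$ edges. Lemma 2.3 now gives a total time of $O(n^{4+o(1)})$.

**Correctness Analysis.** The set $F$ is always feasible. No link covers two members of $\mathcal D$. By Lemma 2.1, every feasible set therefore has at least $\sum_{X\in\mathcal D}(k-|S_X|)=|F|$ links. This proves Theorem 1.1, given the three claims.

### 3.1 Basic Properties of Traces

**Observation 3.5.** *Let $X,Y$ be dependent cuts, not necessarily tight, and let $(g,W)$ be an entry that blocks neither. If $g$ is not diagonal for $X,Y$, then the entry does not block $X\vee Y$.*

**Proof.** Suppose that it does, and let $g=(u,v)$. Then $R_W$ meets both $R_X$ and $R_Y$, and we may assume that $u\in L_X$. As $X$ is not blocked, $v\in R_X$. As $X\vee Y$ is blocked, it follows that $v\notin R_Y$. As $Y$ is not blocked, $u\notin L_Y$. So $g$ is diagonal, a contradiction. ∎

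With Lemma 2.2, this shows that each $\mathcal U_r$ is closed under the operation $\vee$ on dependent pairs. This holds for every sequence of entries.

**Observation 3.6.** *In a trace, if $X\in\mathcal U_r$ and $W_r$ are dependent, then $X\preceq W_r$. In particular, $\{W_1,\dots,W_q\}$ is cross-free.*

**Proof.** Let $f_r=(u,v)$. This link is not diagonal for $X,W_r$, so $u\in L_X$ or $v\in R_X$. Since entry $r$ does not block $X$, we have $v\in R_X$ in either case. Thus $f_r$ covers $X\vee W_r\in\mathcal U_{r-1}$, and the maximality of $W_r$ gives $X\preceq W_r$. For the last statement, note that $W_{r'}\in\mathcal U_r$ whenever $r'>r$. ∎

**Lemma 3.7.** *Suppose we are given a feasible $F$, a link $f\in F$, and a trace of length $q=O(n)$. With one flow computation and $O(n^2)$ further work, we can compute each of the following, or determine that it does not exist:*

1. *the smallest tight cut covered by $f$;*
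2. *the largest cut of $\mathcal U_q$ covered by $f$.*

**Proof.** Let $f=(s,t)$. We build a network with a source $a$, a sink $b$, and nodes $v^+,v^-$ for each $v\in V$. It has the following edges, where infinity is represented by $4n^2$:

- $(a,v^+)$ of capacity $1$, or infinity if $v=s$;
- $(v^-,b)$ of capacity $1$, or infinity if $v=t$;
- $(u^+,v^-)$ of infinite capacity, if $u=v$ or $(u,v)\in E$;
- $(u^+,v^-)$ of capacity $1$, if $(u,v)\in F$.

For a sink side $Q$, let $X(Q)=(\{u:u^+\notin Q\},\{v:v^-\in Q\})$. This is a bijection between the finite $a$-$b$ cuts and the cuts covered by $f$. The capacity corresponding to $X$ is
$$(n-|L_X|)+(n-|R_X|)+c_F(X)=n+k+\sigma_F(X).$$
Moreover, $X(Q)\preceq X(Q')$ exactly when $Q\supseteq Q'$.

Compute an integral maximum flow. If its value exceeds $n+k$, then $f$ covers no tight cut. Otherwise, the tight cuts covered by $f$ correspond to the minimum $a$-$b$ cuts. For item 1, let $Q$ consist of the nodes not reachable from $a$ in the residual network.

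For item 2, start with the set $Q$ of nodes that can reach $b$ in the residual network. We keep $Q$ free of entering residual edges, and maintain the invariant that $Q\subseteq Q'$ whenever $X(Q')\in\mathcal U_q$. If no entry blocks $X(Q)$, then it is the required cut.

Otherwise, let $((u,v),W)$ block $X(Q)$, so that $u^+,v^-\notin Q$. Consider any $Q'$ with $X(Q')\in\mathcal U_q$. Since $Q'\supseteq Q$, the right side of $X(Q')$ meets $R_W$. This cut is not blocked, so $Q'$ contains $u^+$ or $v^-$. The residual network has an edge between these two nodes in one of the two directions. Let $x$ be its tail. No residual edge enters $Q'$, so $x\in Q'$.

We therefore add to $Q$ the node $x$ and all nodes that can reach it. If this adds $a$, then no $Q'$ exists. Otherwise we repeat.

There are $O(n)$ repetitions, and the graph searches take $O(n^2)$ time in total. For each entry, we keep a bit recording whether $R_W$ meets the current right side. Updating these bits costs $O(q)$ per added node, and finding a blocking entry costs $O(q)$ per repetition. ∎

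After merging $a$ with $s^+$ and $b$ with $t^-$, every other node of this network has either a single incoming or a single outgoing edge, of capacity one. Dinitz's algorithm thus takes time $O(n^{2.5})$ [ET75]. The only flow computation of a different form is one in Section 3.2, so this gives the $O(n^{4.5})$ bound stated in Section 1.1.

### 3.2 The Initial Solution: Proof of Claim 3.1

With one bipartite flow computation, find a maximum-size set $K$ of links in which each vertex is the tail of at most $\Delta-1$ links and the head of at most $\Delta-1$ links. Let $F_0$ consist of all other links. The links outside any feasible set obey these degree bounds, so $|F_0|\le\mathsf{OPT}$.

Start with the set $F$ of all links, which is feasible. Examine the links of $K$ one at a time, and delete each one that covers no currently tight cut. By Lemma 3.7, this can be done within the claimed bounds.

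Let $F$ be the final set, and let $F_1=F\setminus F_0$. Subsets of infeasible sets are infeasible, so every link of $F_1$ covers an $F$-tight cut. It remains to prove that $|F_1|\le4n$.

If $(s,t)\in F_1$, then $|M^+(s)|,|M^-(t)|\le\Delta-2$. By (1), every tight cut covered by $(s,t)$ is therefore proper.

Consider the multisets of $|F_1|$ tight cuts in which every link of $F_1$ covers some member. Choose one that maximizes $\sum_X h(X)^2$, where $h(X)=|L_X|-|R_X|$. Suppose that two members $X,Y$ cross. By Lemma 2.2, replacing them with $X\wedge Y$ and $X\vee Y$ gives another such multiset. We have
$$h(X\wedge Y)+h(X\vee Y)=h(X)+h(Y),\qquad h(X\vee Y)>\max\{h(X),h(Y)\},$$
so the sum of squares increases, a contradiction.

The multiset is thus cross-free. Applying Lemma 2.4 to its distinct proper members gives $|F_1|\le4n$. ∎

### 3.3 Implementing Search: Proof of Claim 3.3

The procedure starts from the empty trace and extends it. Let $q$ be the current length, and call $W_r$ *alive* if $W_r\in\mathcal U_q$. For a link $f=(s,t)\in F$, define the cut
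$$T_f=(M^-(t)\cup\{s\},\;\{t\}).$$
We say that $f$ is *settled* if at least one of the following holds:

- **(S1)** $f$ covers an alive cut $W_r$;
- **(S2)** some $W_r$ has left side $\{s\}$;
- **(S3)** $T_f\in\mathcal U_q$.

While an unsettled link $f$ exists, we apply Lemma 3.7 to it. If $f$ is stuck, we return it with the trace. Otherwise, we append the entry $(f,W)$, where $W$ is the largest cut of $\mathcal U_q$ covered by $f$.

**Claim 3.8.** *The following hold throughout the procedure.*

1. *The cuts $W_r$ are distinct, and the alive ones are pairwise independent.*
2. *No $W_r$ has a right side of size one.*
3. *For each vertex $s$, at most one $W_r$ has left side $\{s\}$, and such a cut is alive.*
4. *$q\le6n$.*

**Proof.** For item 1, a cut $W$ belongs to $\mathcal U_q$ when it is appended. If it equaled an earlier cut, that cut would be alive, and $f$ would satisfy (S1). If two alive cuts are dependent, then Observation 3.6 applies in both directions, so they are equal.

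For item 2, suppose that $W=(L,\{t\})$ is appended for $f=(s,t)$. By (1), $|M^-(t)|=\Delta-1$ and $M^-(t)\subseteq L$. So $T_f$ is tight, and every entry that blocks $T_f$ also blocks $W$. Then $f$ satisfied (S3), a contradiction.

For item 3, once a cut with left side $\{s\}$ is appended, all links with tail $s$ satisfy (S2). No later entry has a link with tail $s$. So no later entry blocks this cut or has the same left side.

For item 4, at most $n$ of the cuts are not proper, by items 2 and 3. At most $5n$ are proper, by Observation 3.6 and Lemma 2.4. ∎

**Running Time.** There are at most $6n+1$ calls to Lemma 3.7. When an entry is appended, we test whether it blocks each $W_r$ in $O(n)$ time per cut, and whether it blocks each $T_f$ in $O(1)$ time per link. The sets $L\times R$ of the alive cuts are disjoint, so scanning them identifies the links satisfying (S1) in $O(n^2)$ time. Each iteration thus needs $O(n^2)$ time besides its flow computation.

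**Constructing the Certificate.** Suppose that all links are settled. For each vertex $t$ that is the head of a link satisfying (S3), let $T_t=\bigvee_f T_f$, where $f$ ranges over all such links with head $t$. Then $T_t\in\mathcal U_q$.

The cuts $T_t$ have disjoint right sides, so they are pairwise independent. Each $T_t$ is also independent of each $W_r$. Otherwise, Observation 3.6 would give $T_t\preceq W_r$, contradicting item 2 of Claim 3.8.

Let $\mathcal D$ initially consist of the cuts $T_t$ and the alive cuts $W_r$. These are tight and pairwise independent. A link $(s,t)\in F$ that covers none of them must satisfy (S2), so $\mathcal D$ contains a cut $W_r$ with left side $\{s\}$. For each such link, add $t$ to the right side of that cut.

By (1), the result is still a tight cut. Its set $L\times R$ gains only the pair $(s,t)$, which covers no other member, so independence is preserved. Every link of $F$ now covers exactly one member of $\mathcal D$, and so
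$$|F|=\sum_{X\in\mathcal D}c_F(X)=\sum_{X\in\mathcal D}(k-|S_X|).\qquad\blacksquare$$

### 3.4 Implementing Exchange: Proof of Claim 3.4

Let $f=(s,t)$ be the stuck link. If it covers no tight cut, we return $F-f$. Otherwise, we compute the smallest tight cut $Z$ covered by $f$.

Since $f$ is stuck, some entry blocks $Z$. Let $\rho$ be the least index of such an entry, so that $Z\in\mathcal U_{\rho-1}$. Write $f_\rho=(s',t')$, and define
$$f'=(s',t),\qquad F'=F-f+f'.$$
For $r<\rho$, let $f'_r=f'$ if $f_r=f$, and $f'_r=f_r$ otherwise. We return $F'$, the sequence $(f'_1,W_1),\dots,(f'_{\rho-1},W_{\rho-1})$, and the link $f_\rho$.

The running time follows from Lemma 3.7. We must show that $F'$ is feasible, that the sequence is a trace for $F'$, and that $f_\rho$ is stuck. Throughout, $\mathcal U_r$ refers to $F$ and the original trace.

**Preliminary Facts.** Entry $\rho$ blocks $Z$, so $s'\in L_Z$, $t'\notin R_Z$, and $Z,W_\rho$ are dependent. In particular, $f_\rho\ne f$. By the minimality of $Z$,
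$$\text{every $F$-tight cut covered by $f$ has $s'$ on its left side.}\tag{3}$$

If $s\in L_{W_\rho}$, then $Z\wedge W_\rho$ is a tight cut covered by $f$ with $t'$ on its right side, contradicting the minimality of $Z$. Since $f$ is not diagonal for $Z,W_\rho$, we conclude that
$$s\notin L_{W_\rho}\quad\text{and}\quad t\in R_{W_\rho}.\tag{4}$$
Thus $s'\ne s$. The pair $f'$ lies in $L_Z\times R_Z$, so it is a link. It is not in $F$, since otherwise removing $s'$ from $L_Z$ would give a smaller tight cut covered by $f$. Hence $|F'|=|F|$.

**Feasibility.** The slack of a cut $X$ changes in only two cases. We say that $X$ *gains* if $t\in R_X$, $s'\in L_X$ and $s\notin L_X$; its slack then rises by one. We say that $X$ *loses* if $t\in R_X$, $s\in L_X$ and $s'\notin L_X$; its slack then drops by one.

By (3), no $F$-tight cut loses, so $F'$ is feasible. Every $F'$-tight cut is of one of two types:

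- *old*: it is $F$-tight, and it neither gains nor loses;
- *new*: it loses, and its slack under $F$ is $1$.

**Claim 3.9.** *For every $r<\rho$, the cut $W_r$ is $F'$-tight and is covered by $f'_r$.*

**Proof.** If $W_r$ gained, then $f'$ would cover both $W_r$ and $Z$, making them dependent. As $Z\in\mathcal U_r$, Observation 3.6 would give $Z\preceq W_r$, and so $s\in L_{W_r}$, a contradiction. Thus $W_r$ remains tight. It is covered by $f'_r$, using (3) in the case $f_r=f$. ∎

**Claim 3.10.** *For $r<\rho$, the entries $(f_r,W_r)$ and $(f'_r,W_r)$ block the same $F$-tight cuts.*

**Proof.** We may assume that $f_r=f$, so $s,s'\in L_{W_r}$. Let $X$ be $F$-tight, with $t\notin R_X$ and $R_X\cap R_{W_r}\neq\emptyset$. We show that $s\in L_X$ if and only if $s'\in L_X$. Under either assumption, $X$ and $W_r$ are dependent.

If $s\in L_X$, then $X\wedge W_r$ is $F$-tight and covered by $f$, so $s'\in L_X$ by (3). If $s'\in L_X$, then $s\in L_X$, because $f$ is not diagonal for $X,W_r$. ∎

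**Claim 3.11.** *The returned sequence is a trace for $F'$.*

**Proof.** Fix $r<\rho$. Call a cut a *candidate* if it is $F'$-tight, is covered by $f'_r$, and is blocked by none of the first $r-1$ returned entries. By Claims 3.9 and 3.10, $W_r$ is a candidate. By Lemma 2.2 and Observation 3.5 applied to $F'$, the candidates are closed under $\vee$. So it suffices to prove that every candidate $X\succeq W_r$ satisfies $X\preceq W_r$.

Suppose first that $X$ is old. By Claim 3.10, $X\in\mathcal U_{r-1}$. The tail of $f_r$ lies in $L_{W_r}\subseteq L_X$, and $f_r,f'_r$ have the same head. So $f_r$ covers $X$, and hence $X\preceq W_r$.

Suppose now that $X$ is new. Then $s'\notin L_X$, so $f'_r\ne f'$, and hence $f'_r=f_r$. The cuts $X$ and $Z$ are dependent, since $f$ covers both. The cut $X\wedge Z$ is covered by $f$ and does not have $s'$ on its left side, so $\sigma_F(X\wedge Z)\ge1$ by (3). On the other hand, $\sigma_F(X)+\sigma_F(Z)=1$. Lemma 2.2 implies that $X\vee Z$ is $F$-tight, and that no link of $F$ is diagonal for $X,Z$.

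We claim that $X\vee Z\in\mathcal U_{r-1}$. An original entry with link $f$ does not block it, since $t\in R_X\cap R_Z$. Every other entry before position $r$ is unchanged, so it blocks neither $X$ nor $Z$. By Observation 3.5, it does not block $X\vee Z$.

Finally, write $f_r=(u,v)$. This link covers $X$ and is not diagonal for $X,Z$, so $u\in L_Z$ or $v\in R_Z$. The set $R_{W_r}\supseteq R_X$ meets $R_Z$ at $t$, and entry $r$ does not block $Z$. So $v\in R_Z$ in either case. Thus $f_r$ covers $X\vee Z$, and the maximality of $W_r$ gives $X\preceq X\vee Z\preceq W_r$. ∎

**Claim 3.12.** *The link $f_\rho\in F'$ is stuck for the returned trace.*

**Proof.** Suppose that $f_\rho$ covers an $F'$-tight cut $X$ that no returned entry blocks. Since $s'\in L_X$, this cut does not lose, so it is old. By Claim 3.10, $X\in\mathcal U_{\rho-1}$, and hence $X\preceq W_\rho$. Now (4) gives $s\notin L_X$ and $t\in R_X$. So $X$ gains, which is impossible for an old cut. ∎

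The returned trace has length $\rho-1<q$. This completes the proof of Claim 3.4, and with it the proof of Theorem 1.1.

## A Missing Proofs from Section 2

**Proof of Lemma 2.1.** A vertex-cut of $G+F$ is a cut $X$ with $c_F(X)=0$. If all slacks are non-negative, then every such cut has $|S_X|\ge k$, so $F$ is feasible.

Conversely, suppose that some cut has negative slack. Choose such a cut $X$ minimizing $|L_X|+|R_X|$, and suppose that a link $(u,v)\in F$ covers it. If $|L_X|\ge2$, then removing $u$ from $L_X$ does not increase the slack, contradicting the choice of $X$. The case $|R_X|\ge2$ is symmetric. If both sides are single vertices, then $\sigma_F(X)=\Delta-1\ge0$, again a contradiction. So $c_F(X)=0$, and $X$ is a vertex-cut of $G+F$ with $|S_X|<k$. ∎

**Proof of Lemma 2.2.** The sizes of the four sides have the same sum for $X,Y$ as for $X\wedge Y,X\vee Y$. It remains to compare the contributions of each link $(u,v)$.

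If $u\in L_X\cap L_Y$, the link contributes to both sides of the identity the number of sets among $R_X,R_Y$ that contain $v$. If $u\in L_X\setminus L_Y$, it contributes one to the left-hand side exactly when $v\in R_X$. In that case it covers $X\vee Y$ if $v\in R_Y$, and is diagonal otherwise. If $v\notin R_X$, it contributes to neither side. The case $u\in L_Y\setminus L_X$ is symmetric, and all other links contribute nothing. ∎
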